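\documentclass[11pt, reqno]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gm}{\mathfrak{g}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Volume inequalities and approximate rigidity]{Volume inequalities and approximate marked length spectrum rigidity in pinched negative curvature}
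\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Croke conjectured that one cannot decrease the volume of a closed negatively curved manifold without shortening some free homotopy class. We prove this, with the case of equality and against arbitrary Riemannian competitors, for every $1/5$-pinched three-manifold and under an explicit pinching condition in each higher dimension. Under the same conditions all compact domains in Hadamard manifolds are minimal fillings. We also show that, in every dimension, finitely many closed geodesics approximately determine a $1/5$-pinched metric. If two such metrics have lengths that agree to within a factor $1\pm\ep$ up to length $L$, then they are bi-Lipschitz diffeomorphic with constant $1+C(\ep+1/L)^{1/(3n+2)}$. The metrics are not assumed to be close to each other, and neither has to be locally symmetric.
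\end{abstract}
\maketitle

\section{Introduction}

\subsection{Lengths and volumes}
Let $(M,\gm)$ be a closed Riemannian manifold of dimension $n$ with fundamental group $\G$. Its \emph{marked length spectrum} assigns to a non-trivial conjugacy class $[\gamma]$ the length $\ell_\gm[\gamma]$ of a shortest loop in that class. Burns and Katok \cite{BK} conjectured that in negative curvature this function determines the metric. The conjecture was proved for surfaces by Otal \cite{otal} and Croke \cite{croke}. Hamenst\"adt \cite{ham}, using \cite{BCG}, proved it when one metric is locally symmetric, and Guillarmou and Lefeuvre \cite{GL} proved it for metrics that are close in a high $C^k$ norm.

A companion conjecture of Croke (see \cite{croke.survey,CD,GL}) concerns inequalities: if $\gm$ is negatively curved and $\ell_{\gm_\ast}\ge\ell_\gm$, then $\gm_\ast$ should have at least the volume of $\gm$, with equality only for isometric metrics. Given a homotopy equivalence $M_\ast\to M$, we identify the fundamental groups and, as in \cite{CR}, consider the \emph{dilation}
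\[
\Dil(\gm,\gm_\ast)=\sup_{[\gamma]}\frac{\ell_\gm[\gamma]}{\ell_{\gm_\ast}[\gamma]}.
\]
The conjecture says that the dilation controls volume as a Lipschitz constant would. This is so even though metrics with longer closed geodesics need not admit a contracting diffeomorphism to $(M,\gm)$ \cite{GMR}. Croke and Dairbekov \cite{CD} proved the conjecture for negatively curved surfaces and within a conformal class. It follows from \cite{BCG} when $\gm$ is locally symmetric, and a local version is proved in \cite{GL}. Hamenst\"adt \cite{ham} showed that \emph{equal} marked length spectra give equal volumes when one Anosov splitting is $C^1$, and Butt \cite{butt.1} gave an approximate form of this result.

Our first theorem is global and allows variable curvature. Put
\[
b_3=\sqrt5\qquad\text{and}\qquad b_n=\frac{n+1}{n-1}\quad\text{for }n\ge4.
\]

\begin{theorem}\label{thm.volume}
Let $(M,\gm)$ be a closed manifold of dimension $n\ge3$ whose sectional curvatures lie in $[-b_n^2\lam^2,-\lam^2]$ for some $\lam>0$. Let $(M_\ast,\gm_\ast)$ be any closed Riemannian manifold and $h:M_\ast\to M$ a homotopy equivalence. Then
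\[
\Vol(M,\gm)\le \Dil(\gm,\gm_\ast)^n\,\Vol(M_\ast,\gm_\ast),
\]
with equality if and only if $h$ is homotopic to a homothety.
\end{theorem}

Nothing is assumed about the curvature of $\gm_\ast$. In dimension three the theorem covers all quarter-pinched metrics. For $n\ge4$ it applies to manifolds that have no locally symmetric metric, such as sufficiently pinched Gromov--Thurston manifolds \cite{GT}.

The proof does not depend on the group action, and so it also gives a result on Gromov's filling problem \cite{gromov}.

\begin{theorem}\label{thm.filling}
Let $Y$ be a Hadamard manifold of dimension $n\ge3$ with sectional curvatures in $[-b_n^2\lam^2,-\lam^2]$, and let $\Omega\subset Y$ be a compact domain with smooth boundary. If $W$ is a compact connected Riemannian $n$-manifold with $\partial W=\partial\Omega$ and $d_W\ge d_Y$ on $\partial\Omega\times\partial\Omega$, then $\Vol(W)\ge\Vol(\Omega)$.
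\end{theorem}

Burago and Ivanov \cite{BI1,BI2} proved such inequalities for small smooth perturbations of Euclidean and real hyperbolic domains. Ruan \cite{ruan} treated perturbations of the other rank one symmetric spaces.

\subsection{Approximate rigidity}
Butt \cite{butt.2} asked how well a metric is determined by finitely many closed geodesics. She showed that the lengths up to a cutoff $L$ approximately determine the whole marked length spectrum, and Cantrell and Reyes \cite{CR} reduced the error to $O(1/L)$. To reach the metric one then needs a stability theorem. Such theorems are known for surfaces \cite{butt.1,butt.3}, when one metric is locally symmetric \cite{butt.1}, and for metrics that are already $C^k$-close \cite{GL,GKL}. We prove one under a pinching condition that does not depend on the dimension.

\begin{theorem}\label{thm.approx}
Let $(M,\gm)$ be a closed manifold of dimension $n\ge2$ with sectional curvatures in $[-5\lam^2,-\lam^2]$. There are $C,\ep_0>0$, depending only on $(M,\gm)$ and $\lam$, with the following property. Let $(M_\ast,\gm_\ast)$ be a closed manifold with sectional curvatures in the same interval, and fix an isomorphism $\G\cong\pi_1(M_\ast)$. Suppose that $\ep\ge0$ and $L>0$ satisfy $\ep+1/L\le\ep_0$, and that
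\[
\left|\frac{\ell_{\gm_\ast}[\gamma]}{\ell_\gm[\gamma]}-1\right|\le\ep\qquad\text{whenever }0<\ell_{\gm_\ast}[\gamma]\le L.
\]
Then the isomorphism is induced by a diffeomorphism $\phi:M\to M_\ast$ such that
\[
\bigl|\,|d\phi(v)|-1\bigr|\le C\left(\ep+\frac1L\right)^{1/(3n+2)}\qquad\text{for every unit vector }v.
\]
\end{theorem}

In particular, finitely many lengths determine the smooth structure. The limiting case $\ep=0$, $L\to\infty$ is the Burns--Katok conjecture for these metrics. Earlier results for pinched metrics with equal marked length spectra concern the regularity of the conjugacy between the geodesic flows \cite{GRH}, and extensions of the boundary map with bounded distortion \cite{biswas,biswas.2}.

\begin{remark}
We do not settle either conjecture for arbitrary negatively curved metrics. Pinching is used in an essential way in Lemma \ref{lem.paraboloid}. We do not expect the pinching constants or the exponent in Theorem \ref{thm.approx} to be optimal.
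\end{remark}

\subsection{Ideas behind the proofs}
A point of a second space determines a function $f$ on the boundary of $Y$, namely a difference of Busemann functions. At each $y\in Y$ we regard $f$ as a function on the unit tangent sphere, regularise it by a sup-convolution, and take the first moment. For the support function of a convex body this moment is the Steiner point \cite{schneider}, so we call the resulting vector field the \emph{Steiner field}. Its derivative involves only the second fundamental forms of horospheres. For a suitable kernel, pinching makes this derivative an average of terms that lie in a fixed paraboloid.

For Theorems \ref{thm.volume} and \ref{thm.filling} we send $f$ to the zero of its Steiner field and show that this does not increase volume. The scheme of embedding into a function space and projecting back is that of Besson--Courtois--Gallot \cite{BCG} and Burago--Ivanov \cite{BI1,BI2}. What is new is the projection, which gives a sharp Jacobian bound without reference to a symmetric model.

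For Theorem \ref{thm.approx} the zero might not be unique. We instead use the Steiner fields of both metrics to define a flow on the product of the universal covers. Up to a small error, this flow decreases the area of every $n$-dimensional submanifold. The area of a graph cannot be reduced to zero, and this forces $f$ to be small along some graph. Producing area-decreasing variations by averaging over a sphere is in the spirit of Lawson and Simons \cite{LS}.

\subsection*{Organisation}
Section \ref{sec.prelim} fixes notation and lists the results that we quote. The Steiner field is constructed in Section \ref{sec.steiner}. Theorems \ref{thm.volume} and \ref{thm.filling} are proved in Section \ref{sec.volume}, and Theorem \ref{thm.approx} in Section \ref{sec.approx}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Busemann functions}
Let $Y$ be a Hadamard manifold of dimension $n\ge2$ with sectional curvatures in $[-\Lam^2,-\lam^2]\subset\R_{<0}$. For $\xi\in\partial Y$ let $B_\xi$ be the Busemann function vanishing at a base point $o$. The unit vector field $u_\xi=-\nabla B_\xi$ points towards $\xi$. By \cite{HIH}, $B_\xi$ is $C^2$ and its Hessian $U_\xi$ satisfies
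\begin{equation}\label{eq.hessian}
U_\xi u_\xi=0\qquad\text{and}\qquad \lam\le U_\xi\le\Lam\ \text{ on }u_\xi^\perp.
\end{equation}
We have $\max_\xi\,(B_\xi(y)-B_\xi(y'))=d(y,y')$. We write $(\cdot|\cdot)_y$ for the Gromov product. For $\xi\ne\eta$ the quantity $2(\xi|\eta)_y-B_\xi(y)-B_\eta(y)$ is independent of $y$.

\begin{lemma}\label{lem.angle}
For $\xi\neq\eta$ we have $e^{-\Lam(\xi|\eta)_y}\le\frac12|u_\xi(y)-u_\eta(y)|\le e^{-\lam(\xi|\eta)_y}$.
\end{lemma}

\begin{proof}
Follow the ray from $y$ to $\xi$ and put $c=\ip{u_\xi}{u_\eta}$. Along the ray $2(\xi|\eta)$ has derivative $-(1+c)$ and tends to $0$, while $c\to-1$. Since $c'=-\ip{U_\eta u_\xi}{u_\xi}$, the derivative of $\log(1-c)$ lies between $\lam(1+c)$ and $\Lam(1+c)$. Integrate, and use $|u_\xi-u_\eta|^2=2(1-c)$.
\end{proof}

\subsection{Translation lengths}
For a hyperbolic isometry $\gamma$ of $Y$ with attracting point $\gamma^+$, the translation length is
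\begin{equation}\label{eq.length}
\ell_Y[\gamma]=B_{\gamma^+}(\gamma^{-1}o)=d(o,\gamma o)-2(\gamma^{-1}o|\gamma^+)_o.
\end{equation}
Suppose that $\G$ acts on $Y$ freely, properly and cocompactly by isometries. We use the following facts.
\begin{enumerate}
\item[(F1)] There are a finite set $F\subset\G$ and a constant $C$ such that $d(o,\gamma o)\le\max_{s\in F}\ell_Y[\gamma s]+C$ for all $\gamma\in\G$ \cite[Lem.~3.2]{CR}.
\item[(F2)] If $F\subset\G$ is finite, symmetric and contains the identity, then some $y\in Y$ satisfies $\max_{s\in F}d(y,sy)\le\max_{s\in F^2}\ell_Y[s]+C$, where $C$ depends only on $\lam$ \cite[Thm.~1.4]{BF}.
\item[(F3)] If $\lam=1$ then $e^{-(\cdot|\cdot)_o}$ satisfies the triangle inequality on $Y\cup\partial Y$ \cite{NS}.
\end{enumerate}

\section{The Steiner field}\label{sec.steiner}

We keep the notation of Section \ref{sec.prelim}, and put
\[
\bar\lam=\frac{\Lam+\lam}2,\qquad\omega=\frac{\Lam-\lam}{\Lam+\lam},\qquad D(c)=c^2+\omega^2(1-c^2).
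\]

\subsection{Profiles}
A \emph{profile} is a $C^1$ function $G:[-1,1]\to\R$ with $G(1)=0$ and $\kappa:=-G'>0$. Given a profile and $\tau>0$, we write $m=\bar\lam\kappa$ and
\[
Q(c)=m(c)^2D(c)-2m(c)(\tau+c)+(1+\tau)^2.
\]

\begin{definition}
The profile $G$ is \emph{$\tau$-admissible} if there is $c_\ast\in(-1,0)$ such that $Q\le0$ on $[c_\ast,1]$ and $G(c_\ast)-G(0)>\lam^{-1}\log2$.
\end{definition}

\begin{lemma}\label{lem.profiles}
\begin{enumerate}
\item If $\Lam/\lam=\sqrt5$, there is a $1$-admissible profile such that $\kappa\ge1/\lam$, and $Q\le-\frac1{250}m^2(1-c^2)$ on $[c_\ast,1]$.
\item If $n\ge3$ and $\Lam/\lam=(n+1)/(n-1)$, there is a $\frac2{n-1}$-admissible profile.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Rescale so that $\lam=1$. Then $2/\bar\lam>1.23$ and $\omega^2<0.146$. Put $c_\ast=-3/20$ and $m=2/p$, where $p$ is constant on $[-1,c_\ast]$ and its graph over $[c_\ast,1]$ is the polygon with vertices
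\[
(-\tfrac3{20},\tfrac13),\qquad(-\tfrac1{10},\tfrac14),\qquad(0,\tfrac15),\qquad(1,1).
\]
Since $p\le1$ we have $\kappa\ge1$. For $\tau=1$,
\[
\frac{Q}{m^2}=\frac{20p^2-20(1+c)p+17c^2+3}{20}-\Bigl(\frac3{20}-\omega^2\Bigr)(1-c^2).
\]
The numerator on the right is a convex function of $(c,p)$. It is non-positive at the four vertices, hence on the polygon, which gives the bound on $Q$. Finally, Jensen's inequality on the first two edges gives
\[
G(c_\ast)-G(0)=\frac2{\bar\lam}\int_{c_\ast}^0\frac{dc}p\ge1.23\Bigl(\frac6{35}+\frac49\Bigr)>\log2.
\]

(2) Rescale so that $\bar\lam=1$. Then $\omega=1/n$ and $\lam=(n-1)/n$. Put $\tau=2/(n-1)$ and $c_\ast=-1/(2n)$. Let $m=(\tau+c)/D$ on $[c_\ast,1]$, and extend $m$ by a constant to the left. The inequality $Q\le0$ reads $(2+(n-1)c)^2\ge(n+1)^2D$, that is,
\[
4(1-c)(1+nc)\ge(1+1/n)^2(1-c^2).
\]
This holds on $[c_\ast,1]$, because there $2(1+nc)\ge1+c$ and $(1+1/n)^2<2$. For $c=-t/n$ with $0\le t\le1/2$ we have $\tau+c\ge(2-t)/(n-1)$ and $D\le5/(4n^2)$. Therefore
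\[
G(c_\ast)-G(0)\ge\frac{4n}{5(n-1)}\int_0^{1/2}(2-t)\,dt=\frac{7}{10\lam}>\frac{\log2}\lam.\qedhere
\]
\end{proof}

For the rest of this section $G$ is a $\tau$-admissible profile. Fix $R>0$ and $0<\mu<G(0)/4$ such that
\begin{equation}\label{eq.R}
G(0)+\lam^{-1}\log2+4\mu\le2R\le G(c_\ast)-4\mu.
\end{equation}

\subsection{The field and its derivative}
Let $y\in Y$, let $dw$ be the uniform probability measure on the unit sphere of $T_yY$, and let $f:\partial Y\to\R$ be continuous. Define
\begin{equation}\label{eq.steiner}
S(w)=\max_{\xi\in\partial Y}\bigl(f(\xi)-G(\ip w{u_\xi(y)})\bigr),\qquad V=n\int S(w)\,w\,dw\in T_yY.
\end{equation}
The function $S$ is Lipschitz with constant $\max\kappa$, and $\min f\le S\le\max f$. For each $w$ choose, measurably, a point $\xi$ at which the maximum is attained, and put
\begin{equation}\label{eq.N}
c=\ip w{u_\xi},\qquad N=u_\xi+\kappa(c)U_\xi w,\qquad\theta=\ip Nw,\qquad N^\perp=N-\theta w.
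\end{equation}
Thus $-N$ is the gradient in $y$ of $B_\xi(y)-G(\ip w{u_\xi(y)})$ when $\xi$ is fixed and $w$ is parallel. Note that $|N|\le1+\Lam\max\kappa$.

In our applications $y$ and $f$ are locally Lipschitz functions of a point $z$ in some manifold. We write $\nabla^hS$ for the gradient in $z$ with $w$ parallel, and $\nabla^vS$ for the gradient along the sphere. By the theorems of Rademacher and Fubini, for almost every $z$ the function $S$ is differentiable at $(z,w)$ for almost every $w$. By dominated convergence, at almost every $z$ we have
\begin{equation}\label{eq.dV}
\nabla_EV=n\int\ip{\nabla^hS}E\,w\,dw\qquad\text{for all tangent vectors }E.
\end{equation}
Freezing the maximiser $\xi$ in \eqref{eq.steiner} gives a function that touches $S$ from below. The two derivatives therefore agree wherever both exist.

\begin{lemma}\label{lem.paraboloid}
If $\max f-\min f<G(c_\ast)$, then for every $w$ we have $c>c_\ast$ and
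\[
|N^\perp|^2\le2\tau(\theta-1)+Q(c).
\]
In particular $\theta\ge1$.
\end{lemma}

\begin{proof}
We have $G(c)=f(\xi)-S(w)<G(c_\ast)$, so $c>c_\ast$. By \eqref{eq.hessian} the operator $(U_\xi-\lam)(\Lam-U_\xi)$ is non-negative on $u_\xi^\perp$, so
\[
|U_\xi w|^2\le2\bar\lam\ip{U_\xi w}w-\lam\Lam(1-c^2).
\]
Now $\kappa\ip{U_\xi w}w=\theta-c$ and $\lam\Lam=(1-\omega^2)\bar\lam^2$. It follows that
\begin{align*}
|N^\perp|^2=1+\kappa^2|U_\xi w|^2-\theta^2
&\le1+2m(\theta-c)-(1-\omega^2)m^2(1-c^2)-\theta^2\\
&=2\tau(\theta-1)+Q(c)-(\theta+\tau-m)^2.\qedhere
\end{align*}
\end{proof}

The previous lemma requires $f$ to have small oscillation. The next one will keep us in the region where this is the case.

\begin{lemma}\label{lem.inward}
There is $a=a(n,G,\mu)>0$ with the following property. Suppose that $\xi\in\partial Y$ satisfies $f(\xi)\ge\max\{R,\max f\}-\mu$, and that
\[
f(\xi)+f(\eta)\le2(\xi|\eta)_y+\mu\qquad\text{whenever }\ip{u_\xi(y)}{u_\eta(y)}\le0.
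\]
Then $\ip V{u_\xi(y)}\ge a$.
\end{lemma}

\begin{proof}
Write $u=u_\xi(y)$. For $\ip wu>0$ let $\bar w=w-2\ip wuu$ be the reflection of $w$. Then
\begin{equation}\label{eq.reflect}
\ip Vu=n\int_{\ip wu>0}\bigl(S(w)-S(\bar w)\bigr)\ip wu\,dw.
\end{equation}
Let $\eta$ attain the maximum defining $S(\bar w)$.

Suppose first that $\ip u{u_\eta}\le0$. Lemma \ref{lem.angle} gives $2(\xi|\eta)_y\le\lam^{-1}\log2$, so
\[
S(\bar w)\le f(\eta)\le-f(\xi)+\lam^{-1}\log2+\mu.
\]
Since $S(w)\ge f(\xi)-G(0)$, it follows from \eqref{eq.R} that $S(w)-S(\bar w)\ge\mu$.

Suppose next that $\ip u{u_\eta}>0$. Then $\ip w{u_\eta}>\ip{\bar w}{u_\eta}$, so $S(w)\ge S(\bar w)$. Fix $t\in(0,1/2)$ so small that $G(t)-G(1-t)\ge2\mu$. If $|w-u|\le t$ then $|\bar w+u|\le t$, and so $\ip{\bar w}{u_\eta}\le t$. In that case
\[
S(w)-S(\bar w)\ge\bigl(f(\xi)-G(1-t)\bigr)-\bigl(f(\xi)+\mu-G(t)\bigr)\ge\mu.
\]

The integrand in \eqref{eq.reflect} is thus non-negative, and it is at least $\mu/2$ on the cap $|w-u|\le t$.
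\end{proof}

\section{Volume inequalities}\label{sec.volume}

In this section $n\ge3$ and $\Lam=b_n\lam$. By Lemma \ref{lem.profiles} we may fix a $\tau$-admissible profile with $\tau=2/(n-1)$. Let $\ell^\infty(\partial Y)$ be the space of bounded functions on $\partial Y$ with the supremum norm. Isometries of $Y$ act on it by $(\gamma\beta)(\xi)=\beta(\gamma^{-1}\xi)+B_\xi(\gamma o)$, and $\iota(y)(\xi)=B_\xi(y)$ defines an equivariant isometric embedding of $Y$. Theorems \ref{thm.volume} and \ref{thm.filling} both follow from the next result.

\begin{proposition}\label{prop.retraction}
There is a locally Lipschitz equivariant map $\Phi:\ell^\infty(\partial Y)\to Y$ with $\Phi\circ\iota=\mathrm{id}$ and the following property. If $X$ is a Riemannian $n$-manifold, $x\mapsto\beta_x$ is a $1$-Lipschitz map $X\to\ell^\infty(\partial Y)$, and $\phi(x)=\Phi(\beta_x)$, then at almost every point $|\Jac\phi|\le1$, with equality only if $d\phi$ is a linear isometry.
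\end{proposition}

We first need some linear algebra. We write $w\otimes N$ for the map $E\mapsto\ip NEw$.

\begin{lemma}\label{lem.matrix}
Let $N:S^{n-1}\to\R^n$ be bounded and measurable, and suppose that $\theta=\ip Nw$ satisfies $\theta\ge1+\frac{n-1}4|N^\perp|^2$. Let $H=n\int w\otimes N\,dw$ and let $H_0$ be its symmetric part. Then $H_0$ is positive definite and $\det H\ge\det H_0\ge1$. If $\det H=1$ then $H$ is the identity.
\end{lemma}

\begin{proof}
Let $T$ be symmetric and positive definite. Write $T_w=\ip{Tw}w$ and $(Tw)^\perp=Tw-T_ww$. Completing the square in $N^\perp$ gives
\[
\ip{Tw}N=\theta T_w+\ip{(Tw)^\perp}{N^\perp}\ge T_w-\frac{|(Tw)^\perp|^2}{(n-1)T_w}.
\]
Let $(w,e)$ be a uniformly random orthonormal pair, let $\Pi$ be its span, and let $T_\Pi$ be the restriction to $\Pi$ of the quadratic form $T$. Given $w$, the mean of $\ip{Tw}e^2$ is $|(Tw)^\perp|^2/(n-1)$. Given $\Pi$, the mean of $1/T_w$ is $(\det T_\Pi)^{-1/2}$. Since $T_w$ and $T_e$ have the same mean,
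\begin{equation}\label{eq.planes}
\frac{\tr(TH_0)}n\ge\mathbb E\Bigl[T_e-\frac{\ip{Tw}e^2}{T_w}\Bigr]=\mathbb E\Bigl[\frac{\det T_\Pi}{T_w}\Bigr]=\mathbb E\sqrt{\det T_\Pi}\ge(\det T)^{1/n}.
\end{equation}
For the last step, recall Sz\'asz's inequality \cite[Sec.~7.8]{HJ}: in any orthonormal basis, the product of the principal $2\times2$ minors of $T$ is at least $(\det T)^{n-1}$. Thus $\mathbb E\log\det T_\Pi\ge\frac2n\log\det T$, and we apply Jensen's inequality.

Since \eqref{eq.planes} holds for all $T$, the matrix $H_0$ is positive definite. Taking $T=H_0^{-1}$ gives $\det H_0\ge1$. Adding a non-zero skew-symmetric matrix to a positive definite one strictly increases the determinant, so $\det H\ge\det H_0$.

If $\det H=1$ then $H=H_0$, and equality holds in \eqref{eq.planes} for $T=H_0^{-1}$. Then $\det T_\Pi$ is independent of $\Pi$. As $n\ge3$, this forces $T$ to be scalar, and so $H$ is the identity.
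\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.retraction}]
For $\beta\in\ell^\infty(\partial Y)$ write $f_y(\xi)=B_\xi(y)-\beta(\xi)$.

\emph{Step 1: normalisation.} We use the averaging procedure from the theory of tight spans \cite{dress}. For a bounded function $f$ put
\[
f^\ast(\xi)=\inf_\eta\bigl(2(\xi|\eta)_y-f(\eta)\bigr).
\]
The map $f\mapsto f^\ast$ is $1$-Lipschitz and reverses order. The function $f^\ast$ is continuous, because the infimum does not change if the Gromov product is truncated at a large constant.

Let $f_0=f_y$ and $f_{k+1}=(f_k+f_k^\ast)/2$. For $k\ge1$ we have $f_k(\xi)+f_k(\eta)\le2(\xi|\eta)_y$, that is, $f_k\le f_k^\ast$. Hence $f_k\le f_{k+1}$ and
\[
0\le f_{k+1}^\ast-f_{k+1}\le f_k^\ast-f_{k+1}=\tfrac12(f_k^\ast-f_k).
\]
So $f_k$ converges uniformly to a function $f_\infty$ with $f_\infty=f_\infty^\ast$.

The function $\iota(y)-f_\infty$ is independent of $y$. It depends on $\beta$ in an equivariant and $1$-Lipschitz way, and it equals $\beta$ if $\beta\in\iota(Y)$. It is therefore enough to define $\Phi$ on those $\beta$ for which $f_y=f_y^\ast$. For these, every $f_y$ is continuous and satisfies
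\begin{equation}\label{eq.normalised}
f_y(\xi)+f_y(\eta)\le2(\xi|\eta)_y,\qquad\min f_y\ge-\max f_y.
\end{equation}

\emph{Step 2: the zero of the Steiner field.} Let $V_\beta(y)$ be the vector \eqref{eq.steiner} associated to $y$ and $f_y$. This is a locally Lipschitz vector field. The function $\rho_\beta(y)=\max f_y$ is convex and proper. By \eqref{eq.normalised} and Lemma \ref{lem.inward}, it decreases at rate at least $a$ along the flow of $V_\beta$ wherever $\rho_\beta\ge R$. Hence $\{\rho_\beta\le R\}$ is a non-empty compact convex set that is forward invariant and contains every zero of $V_\beta$. By Brouwer's theorem each time-$t$ map has a fixed point in this set. Letting $t\to0$ gives a zero.

Lemma \ref{lem.paraboloid} applies on the open convex set $O_\beta=\{\rho_\beta<R+\mu\}$, by \eqref{eq.R} and \eqref{eq.normalised}. Since $\tau=2/(n-1)$, it gives the hypothesis of Lemma \ref{lem.matrix}. By \eqref{eq.dV} we have $\nabla V_\beta=-H$ almost everywhere in $O_\beta$. The matrix $H_0$ is uniformly bounded and has determinant at least $1$, so $H_0\ge a'$ for a constant $a'>0$. Consequently $\ip{V_\beta}{\dot y}$ decreases at rate at least $a'$ along almost every unit speed geodesic in $O_\beta$, and by continuity along every one. So the zero is unique, and we call it $\Phi(\beta)$.

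The map $\Phi$ is equivariant, and $\Phi(\iota(y))=y$ because $f=0$ gives $S=0$. If $\|\beta-\beta'\|<\mu$, then $\Phi(\beta)\in O_{\beta'}$ and $|V_{\beta'}(\Phi(\beta))|\le n\|\beta-\beta'\|$. Hence $d(\Phi(\beta),\Phi(\beta'))\le n\|\beta-\beta'\|/a'$.

\emph{Step 3: the Jacobian.} By Step 1 we may assume that each $\beta_x$ is normalised. Let $S(x,w)$ be the function \eqref{eq.steiner} associated to $\beta_x$ at the point $\phi(x)$. Suppose that $\phi$ is differentiable at $x$ and that $S$ is differentiable at $(x,w)$. Let $\xi$ be the chosen maximiser, and extend $w$ by radial parallel transport from $\phi(x)$. The function
\[
x'\mapsto S(x',w)-B_\xi(\phi(x'))+G\bigl(\ip w{u_\xi(\phi(x'))}\bigr)
\]
is at least $-\beta_{x'}(\xi)\ge-\beta_x(\xi)-d(x,x')$, with equality at $x'=x$. Its gradient $v(w)$ at $x$ therefore has norm at most $1$, and $\nabla^hS=v(w)-d\phi^{T}N$.

Since $V_{\beta_x}(\phi(x))=0$ for all $x$, equation \eqref{eq.dV} gives
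\[
H\,d\phi=J,\qquad\text{where }J=n\int w\otimes v(w)\,dw,
\]
at almost every $x$. The coordinate functions of $\sqrt n\,w$ are orthonormal in $L^2(dw)$, so Bessel's inequality gives $\tr(J^TJ)\le n$. Hence $|\det J|\le1$, with equality only if $J$ is a linear isometry. Lemma \ref{lem.matrix} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.volume}]
Rescale $\gm_\ast$ so that the dilation is $1$. Let $X$ and $Y$ be the universal covers of $M_\ast$ and $M$, and let $\tilde h:X\to Y$ be an equivariant lift of $h$. For $x_0\in X$, (F1) gives
\[
d_Y(o,\gamma o)\le\max_{s\in F}\ell_{\gm_\ast}[\gamma s]+C\le d_X(x_0,\gamma x_0)+C'.
\]
By cocompactness, $d_Y(\tilde h(x),\tilde h(x'))\le d_X(x,x')+C''$ for all $x,x'\in X$. The formula
\[
\beta_x(\xi)=\inf_{x'\in X}\bigl(B_\xi(\tilde h(x'))+d_X(x,x')\bigr)
\]
thus defines an equivariant $1$-Lipschitz map $X\to\ell^\infty(\partial Y)$. Its composition with $\Phi$ descends to a Lipschitz map $\phi:M_\ast\to M$ that is homotopic to $h$, and hence surjective. Since $|\Jac\phi|\le1$, the area formula gives the inequality.

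If equality holds then $d\phi$ is a linear isometry almost everywhere, so $\phi$ is $1$-Lipschitz. A $1$-Lipschitz map of degree $\pm1$ between closed oriented Riemannian manifolds of equal volume is an isometry \cite[Appendix C]{BCG}. We apply this to $\phi$, passing to orientation covers if necessary. Conversely, a homothety clearly gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.filling}]
For $x\in W$ put $\beta_x(\xi)=\min_{x'\in\partial W}(B_\xi(x')+d_W(x,x'))$. This map is $1$-Lipschitz, and it agrees with $\iota$ on $\partial W$ because $d_W\ge d_Y$ there. So $\phi(x)=\Phi(\beta_x)$ restricts to the inclusion of $\partial\Omega$. By degree theory modulo $2$ its image contains $\Omega$, and the area formula gives $\Vol(\Omega)\le\Vol(W)$.
\end{proof}

\section{Approximate rigidity}\label{sec.approx}

We now prove Theorem \ref{thm.approx}. Rescale so that $\lam=1$ and $\Lam=\sqrt5$, and use the profile from Lemma \ref{lem.profiles} (1). In this section $X$ and $Y$ are the universal covers of $M$ and $M_\ast$. Both have dimension $n$, and we identify their boundaries with $\partial\G$. The letter $C$ denotes constants that depend only on $(M,\gm)$.

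By the theorem of Cantrell and Reyes \cite[Thm.~1.1]{CR}, when $L$ is large the hypothesis of Theorem \ref{thm.approx} implies that $|\ell_Y/\ell_X-1|\le\ep+C/L$ on all non-trivial classes. After renaming, it is enough to assume that
\begin{equation}\label{eq.close}
|\ell_Y[\gamma]-\ell_X[\gamma]|\le\ep\,\ell_X[\gamma]\qquad\text{for all }\gamma\in\G
\end{equation}
and to find a diffeomorphism with distortion at most $C\ep^{1/(3n+2)}$. We assume throughout that $\ep>0$ is small in terms of $(M,\gm)$, and put $\delta=\ep\log(1/\ep)$.

\subsection{Comparing Busemann functions}
Fix $x_0\in X$. By (F2) and \eqref{eq.close}, there is $y_0\in Y$ that is moved a distance at most $C$ by a fixed finite generating set of $\G$. Hence $d_Y(y_0,\gamma y_0)\le Cd_X(x_0,\gamma x_0)$. By (F1) for $X$ we also have $d_X(x_0,\gamma x_0)\le2d_Y(y_0,\gamma y_0)+C$. So $\gamma x_0\mapsto\gamma y_0$ is a quasi-isometry with uniform constants. Identifying $\G$ with both orbits, we obtain
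\begin{equation}\label{eq.qi}
C^{-1}(\cdot|\cdot)_{x_0}-C\le(\cdot|\cdot)_{y_0}\le C(\cdot|\cdot)_{x_0}+C\qquad\text{on }\G\cup\partial\G.
\end{equation}
We normalise the Busemann functions $B^X_\xi$ and $B^Y_\xi$ at $x_0$ and $y_0$. Put $\Delta(\xi,\eta)=(\xi|\eta)_{y_0}-(\xi|\eta)_{x_0}$, and call $\xi,\eta$ \emph{$r$-separated} if $(\xi|\eta)_{x_0}\le r$.

The next lemma is an effective form of Otal's observation that lengths determine cross-ratios \cite{otal.2}. A related estimate appears in \cite{butt.1}.

\begin{lemma}\label{lem.cross}
If each of $\xi,\xi'$ is $r$-separated from each of $\eta,\eta'$, then
\[
|\Delta(\xi,\eta)+\Delta(\xi',\eta')-\Delta(\xi,\eta')-\Delta(\xi',\eta)|\le C_r\delta.
\]
\end{lemma}

\begin{proof}
Since $\G$ fixes no boundary point and $\G\cup\partial\G$ is compact, there is a finite set $F\subset\G$ such that $\min_{s\in F}(p|sq)_{x_0}\le C$ for all $p,q\in\G$. Let $T$ be large. Choose $\gamma_1,\gamma_2\in\G$ within distance $C$ of the points at distance $T$ along the rays from $x_0$ to $\xi$ and $\eta$. Choose $s\in F$ with $(\gamma_1^{-1}|s\gamma_2^{-1})_{x_0}\le C$, and put $\alpha=\gamma_1s\gamma_2^{-1}$. Then
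\[
d_X(x_0,\alpha x_0)=2T+O(1),\qquad(\alpha|\xi)_{x_0}\ge T-C,\qquad(\alpha^{-1}|\eta)_{x_0}\ge T-C.
\]
Construct $\beta\in\G$ in the same way from $\xi'$ and $\eta'$.

Once $T\ge C_r$, each of $\alpha^{-1},\beta^{-1}$ has Gromov product at most $r+C$ with each of $\alpha,\beta$. The broken geodesics that spell out positive words in $\alpha$ and $\beta$ are then uniform quasi-geodesics. Consequently each of the pairs
\[
(\alpha^+,\xi),\quad((\alpha\beta)^+,\xi),\quad(\beta,\xi'),\quad(\beta^+,\xi'),\quad(\alpha^{-1},\eta),\quad(\beta^{-1},\eta'),\quad((\alpha\beta)^{-1},\eta')
\]
has Gromov product at least $T-C_r$ in $X$, and at least $T/C-C_r$ in $Y$ by \eqref{eq.qi}. In either space, \eqref{eq.length} and (F3) give
\begin{align*}
\tfrac12\bigl(\ell[\alpha\beta]-\ell[\alpha]-\ell[\beta]\bigr)
&=(\alpha^{-1}|\alpha^+)+(\beta^{-1}|\beta^+)-((\alpha\beta)^{-1}|(\alpha\beta)^+)-(\alpha^{-1}|\beta)\\
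&=(\xi|\eta)+(\xi'|\eta')-(\xi|\eta')-(\xi'|\eta)+O_r(e^{-T/C}).
\end{align*}
By \eqref{eq.close}, the left-hand sides for $X$ and $Y$ differ by at most $C\ep T$. Take $T=C\log(1/\ep)+C_r$.
\end{proof}

Let $Z=X\times Y$, with the product metric and the diagonal action of $\G$. When the marked length spectra are equal, the function below is the logarithmic derivative of the boundary map studied by Biswas \cite{biswas}.

\begin{proposition}\label{prop.f}
There is a continuous $\G$-invariant function $(z,\xi)\mapsto f_z(\xi)$ on $Z\times\partial\G$, whose gradient in $z=(x,y)$ is jointly continuous, such that:
\begin{enumerate}
\item $\nabla_yf_z(\xi)=-u^Y_\xi(y)$ and $|\nabla_xf_z(\xi)-u^X_\xi(x)|\le C\delta$;
\item $|f_{(x_0,y_0)}|\le C$; and,
\item $|f_z(\xi)+f_z(\eta)-2(\xi|\eta)_y+2(\xi|\eta)_x|\le C_r\delta$ whenever $(\xi|\eta)_x\le r$.
\end{enumerate}
\end{proposition}

\begin{proof}
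For a triple of distinct points put $E(\xi;\eta,\zeta)=\Delta(\xi,\eta)+\Delta(\xi,\zeta)-\Delta(\eta,\zeta)$. By Lemma \ref{lem.cross}, changing one of $\eta,\zeta$ changes $E$ by $O_r(\delta)$, provided that both triples are pairwise $r$-separated. Passing through auxiliary points of the sphere $\partial\G$ that are uniformly separated from the given ones, we may change both.

Fix distinct points $\zeta_1,\zeta_2,\zeta_3$, with indices taken modulo $3$. Take a continuous partition of unity $(\psi_i)$ on $\partial\G$ such that the support of $\psi_i$ avoids $\zeta_{i+1}$ and $\zeta_{i+2}$. Put $k(\xi)=\sum_i\psi_i(\xi)E(\xi;\zeta_{i+1},\zeta_{i+2})$. Then $|k|\le C$ by \eqref{eq.qi}, and $k(\xi)=E(\xi;\eta,\zeta)+O_r(\delta)$ for every pairwise $r$-separated triple. Since $E(\xi;\eta,\zeta)+E(\eta;\xi,\zeta)=2\Delta(\xi,\eta)$, the function
\[
f^1_z(\xi)=k(\xi)+B^Y_\xi(y)-B^X_\xi(x)
\]
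satisfies the inequality in (3) for all $z$ and all $r$-separated $\xi,\eta$.

Put $f^\gamma_z(\xi)=f^1_{\gamma^{-1}z}(\gamma^{-1}\xi)$. The difference $k_\gamma=f^\gamma_z-f^1_z$ is independent of $z$. For $\gamma$ in a fixed finite set, $|k_\gamma(\xi)+k_\gamma(\eta)|\le C_r\delta$ for all $r$-separated pairs. Applying this to the three pairs in a triple gives $|k_\gamma|\le C\delta$.

Finally choose a smooth compactly supported $\chi\ge0$ on $X$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$, and put $f_z=\sum_\gamma\chi(\gamma^{-1}x)f^\gamma_z$. This function is invariant. For $x$ in a compact fundamental domain it differs from $f^1_z$ by $\sum_\gamma\chi(\gamma^{-1}x)k_\gamma$, which is $O(\delta)$ together with its gradient. The three properties follow.
\end{proof}

Put $\rho(z)=\max f_z$. By (1) and (2), $|\rho(x,y)-d_Y(y,y_0)|\le C$ for $x$ in the fundamental domain, so $\rho$ is proper on $Z/\G$. Let $\phi_0(x)$ be the centre of mass \cite{karcher} of the points $\gamma y_0$ with weights $\chi(\gamma^{-1}x)$. Then $\phi_0:X\to Y$ is smooth and equivariant, and $|d\phi_0|\le C$. Its graph lies in $\{\rho<R_1\}$ for some $R_1>R+\mu$ that depends only on $(M,\gm)$.

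Let $K=\{\rho\le R_1\}$. By \eqref{eq.qi} and (3), for $z\in K$ we have
\begin{equation}\label{eq.mobius}
f_z(\xi)+f_z(\eta)=2(\xi|\eta)_y-2(\xi|\eta)_x+O(\delta)\quad\text{if }\min\{(\xi|\eta)_x,(\xi|\eta)_y\}\le1.
\end{equation}
By Lemma \ref{lem.angle}, this covers all pairs that subtend an angle of at least $\pi/2$ at $x$ or at $y$.

\begin{lemma}\label{lem.antipodal}
Let $z\in K$. Then $\min f_z\ge-\rho(z)-C\delta$. If $f_z(\xi)=\rho(z)$, there is $\eta$ with $f_z(\eta)\le-\rho(z)+C\delta$ and $|u^X_\xi(x)+u^X_\eta(x)|\le C\sqrt\delta$.
\end{lemma}

\begin{proof}
For the first claim apply \eqref{eq.mobius} to pairs that are antipodal at $x$. For the second, let $\eta$ be antipodal to $\xi$ at $y$. Then $f_z(\eta)=-\rho(z)-2(\xi|\eta)_x+O(\delta)$. The first claim now gives $(\xi|\eta)_x\le C\delta$, and we conclude by Lemma \ref{lem.angle}.
\end{proof}

\subsection{An area-decreasing flow}
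For $z=(x,y)$, let $S^Y,V^Y$ be given by \eqref{eq.steiner} for the point $y$ and the function $f_z$. Let $S^X,V^X$ be given by the same formulas in $X$, for the point $x$ and the function $-f_z$. Then $\bV=(V^X,V^Y)$ is an invariant, locally Lipschitz vector field on $Z$. Both $\bV$ and $\nabla\bV$ are bounded by $C$ near $K$. Let $\sigma(z)$ be the variance of $S^Y(z,\cdot)$ with respect to $dw$. It is a continuous function of $z$.

We identify an $n$-plane in $T_zZ$ with the orthogonal projection $P$ onto it, and write $\dv_P\bV=\tr(P\circ\nabla\bV)$. This is the rate at which $\bV$ expands area along $P$.

\begin{proposition}\label{prop.flow}
\begin{enumerate}
\item If $R\le\rho(z)\le R_1$ and $f_z(\xi)=\rho(z)$, then $\ip{\nabla_zf_z(\xi)}{\bV}\le-a$.
\item At almost every point of $\{\rho<R+\mu\}$ we have $\dv_P\bV\le-C^{-1}\sigma+C\delta$ for all $n$-planes $P$.
\item On $\{\rho\le R\}$ we have $\rho\le C\sigma^{1/(n+1)}+C\delta$.
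\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $\eta$ as in Lemma \ref{lem.antipodal}. By \eqref{eq.mobius}, Lemma \ref{lem.inward} applies to $(f_z,\xi)$ in $Y$ and to $(-f_z,\eta)$ in $X$. Hence
\[
\ip{\nabla_zf_z(\xi)}{\bV}\le-\ip{V^Y}{u^Y_\xi}-\ip{V^X}{u^X_\eta}+C\sqrt\delta\le-2a+C\sqrt\delta\le-a.
\]

(2) By \eqref{eq.R} and Lemma \ref{lem.antipodal}, the oscillation of $f_z$ is less than $G(c_\ast)$. So Lemma \ref{lem.paraboloid} applies with $\tau=1$. In the notation \eqref{eq.N}, put $A=(u^X_\xi,-N)$ and $W=(0,w)$. Where $S^Y$ is differentiable we have
\[
|\nabla^hS^Y-A|\le C\delta\qquad\text{and}\qquad|\nabla^vS^Y|^2=\kappa^2(1-c^2).
\]
Moreover $\ip AW=-\theta$ and
\[
|A+W|^2=1+(\theta-1)^2+|N^\perp|^2\le\theta^2+Q(c).
\]
Since $1\le\theta\le C$, the bound on $Q$ in Lemma \ref{lem.profiles} (1) gives $|A+W|\le\theta-C^{-1}|\nabla^vS^Y|^2$. Now $2P-\mathrm{id}$ is an isometry, so
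\[
2\ip{A+W}{PW}\le\ip{A+W}W+|A+W|\le1-C^{-1}|\nabla^vS^Y|^2.
\]
Let $\pi_X,\pi_Y$ be the projections of $T_zZ$ onto its factors. Then $n\int\ip W{PW}\,dw=\tr(P\pi_Y)$. By \eqref{eq.dV} and the Poincar\'e inequality on the sphere,
\[
\dv_P(0,V^Y)=n\int\ip{\nabla^hS^Y}{PW}\,dw\le\frac n2-\tr(P\pi_Y)-C^{-1}\sigma+C\delta.
\]
The same argument in $X$ gives $\dv_P(V^X,0)\le\frac n2-\tr(P\pi_X)+C\delta$. Add the two inequalities and use $\tr P=n$.

(3) Let $f_z(\xi)=\rho$ and $u=u^Y_\xi(y)$, so that $S^Y(u)=\rho$. For $\eta\in\partial\G$ put $c=-\ip u{u^Y_\eta}$. If $c<0$ then $f_z(\eta)-G(c)\le\rho-G(0)$. If $c\ge0$, then Lemma \ref{lem.angle} and $\kappa\ge1$ give
\[
2(\xi|\eta)_y\le\log\frac2{1+c}\le1-c\le G(c),
\]
so $f_z(\eta)-G(c)\le-\rho+C\delta$ by \eqref{eq.mobius}. It follows that
\[
S^Y(u)-S^Y(-u)\ge\min\{2\rho,G(0)\}-C\delta.
\]
As $\rho\le R$, the oscillation $t$ of $S^Y$ satisfies $\rho\le Ct+C\delta$. The function $S^Y$ is uniformly Lipschitz in $w$, so it differs from its mean by at least $t/4$ on a cap of radius $t/C$. Hence $\sigma\ge t^{n+1}/C$.
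\end{proof}

\begin{proposition}\label{prop.near}
For every $x\in X$ there is $y\in Y$ with $\|f_{(x,y)}\|_\infty\le C\delta^{1/(2n+1)}$.
\end{proposition}

\begin{proof}
We work in $Z/\G$, where $K/\G$ is compact. First we smooth $\bV$. Take finitely many charts covering $K/\G$ and a subordinate partition of unity $(\chi_i)$. Let $\bV_i$ be a mollification of $\bV$ in the $i$th chart, and put $\bV'=\sum\chi_i\bV_i$. Then
\[
\nabla\bV'=\sum\chi_i\nabla\bV_i+\sum(\bV_i-\bV)\otimes\nabla\chi_i.
\]
The last sum tends uniformly to zero with the mollification parameter. In a chart, $\dv_P\bV$ is linear in $\bV$ and its bounded first derivatives, with coefficients that are continuous in the point and the plane. Upper bounds for it by continuous functions therefore survive mollification, up to an arbitrarily small error. So we may assume that $\bV'$ satisfies Proposition \ref{prop.flow} (1) with $a/2$ in place of $a$, that it satisfies (2) everywhere on $\{\rho\le R\}$, and that $|\nabla\bV'|\le C$ on $K$.

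Along a trajectory of $\bV'$, the right derivative of $\rho$ is the maximum of $\ip{\nabla_zf_z(\xi)}{\bV'}$ over the maximisers $\xi$ of $f_z$. Hence trajectories that start in $\{\rho<R_1\}$ exist for all positive time, and they lie in $\{\rho\le R\}$ from time $t_0=2R_1/a$ onwards.

Let $\Sigma_t\subset Z/\G$ be the image of the graph of $\phi_0$ under the time-$t$ map. It is a closed $n$-dimensional submanifold, and its area satisfies $|\Sigma_{t_0}|\le C$. The projection $\Sigma_t\to M$ is a $1$-Lipschitz homotopy equivalence, so it is onto. Put
\[
\rho_0(x)=\min_y\rho(x,y),\qquad I=\int_M(\rho_0-C\delta)_+^{n+1},
\]
with $C$ as in Proposition \ref{prop.flow} (3). For $t\ge t_0$, the first variation formula and Proposition \ref{prop.flow} give
\[
\frac d{dt}|\Sigma_t|\le-C^{-1}\int_{\Sigma_t}\sigma+C\delta|\Sigma_t|\le-C^{-1}I+C\delta|\Sigma_t|.
\]
If the right-hand side were negative at $t_0$, the area would decrease at a definite rate forever, which is impossible. Therefore $I\le C\delta$. The function $\rho_0$ is $2$-Lipschitz on the fixed manifold $M$, so $\max\rho_0\le C\delta^{1/(2n+1)}$. Lemma \ref{lem.antipodal} gives the corresponding lower bound for $f$.
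\end{proof}

It remains to smooth the resulting correspondence. We use the centre of mass method \cite{karcher,katsuda}.

\begin{proof}[Proof of Theorem \ref{thm.approx}]
Put $s=\delta^{1/(6n+3)}$. By Proposition \ref{prop.near} there is an equivariant Borel map $q:X\to Y$ with $\|f_{(x,q(x))}\|_\infty\le Cs^3$. By Proposition \ref{prop.f} (1), whenever $d_X(x,x')\le1$ we have
\[
\|f_{(x',y)}-f_{(x,y)}\|_\infty=d_X(x,x')+O(\delta),\qquad\|f_{(x',y)}-f_{(x',y')}\|_\infty=d_Y(y,y').
\]
Taking $y=q(x)$ and $y'=q(x')$ gives $d_Y(q(x),q(x'))=d_X(x,x')+O(s^3)$.

Fix $x_1\in X$, and use normal coordinates at $x_1$ and $q(x_1)$. The curvature is bounded, so on balls of radius $O(s)$ distances agree with Euclidean distances up to $O(s^3)$. Hence on the ball of radius $s$ the map $q$ preserves Euclidean inner products up to $O(s^4)$. Testing against the images of $se_1,\dots,se_n$, where $(e_i)$ is an orthonormal basis, we find a linear isometry $J$ with $q(x')=Jx'+O(s^3)$ on this ball.

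Let $k\ge0$ be a smooth function on $[0,\infty)$ that equals $1$ near $0$ and is supported in $[0,1)$. Define $\phi(x)$ to be the unique point $y$ such that
\[
\int_Xk\bigl(d_X(x,x')/s\bigr)\exp_y^{-1}q(x')\,dx'=0.
\]
The map $\phi$ is smooth and equivariant. In our coordinates the volume density is $1+O(s^2)$, so $\phi(x_1)=O(s^3)$ by radial symmetry.

Divide the left-hand side by $\int k(|x'|/s)\,dx'$ and differentiate at $(x_1,\phi(x_1))$. By Hessian comparison, the derivative in $y$ is $-\mathrm{id}+O(s^2)$. The derivative in $x$ falls on the kernel, whose gradient is $O(1/s)$. After substituting $\exp_y^{-1}q(x')=Jx'+O(s^3)$ and integrating by parts, it equals $J+O(s^2)$. Therefore $d\phi_{x_1}=J+O(s^2)$.

So $\phi$ descends to a local diffeomorphism $M\to M_\ast$. It is a covering that induces the given isomorphism of fundamental groups, and hence it is a diffeomorphism. Finally,
\[
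s^2=\bigl(\ep\log(1/\ep)\bigr)^{2/(6n+3)}\le C\ep^{1/(3n+2)}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \emph{Geom. Funct. Anal.} 5 (1995).

\bibitem{biswas} K. Biswas, On Moebius and conformal maps between boundaries of CAT($-1$) spaces, \emph{Ann. Inst. Fourier} 65 (2015).

\bibitem{biswas.2} K. Biswas, Hyperbolic $p$-barycenters, circumcenters, and Moebius maps, arXiv:1711.02559.

\bibitem{BF} E. Breuillard and K. Fujiwara, On the joint spectral radius for isometries of non-positively curved spaces and uniform growth, \emph{Ann. Inst. Fourier} 71 (2021).

\bibitem{BI1} D. Burago and S. Ivanov, Boundary rigidity and filling volume minimality of metrics close to a flat one, \emph{Ann. of Math.} 171 (2010).

\bibitem{BI2} D. Burago and S. Ivanov, Area minimizers and boundary rigidity of almost hyperbolic metrics, \emph{Duke Math. J.} 162 (2013).

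\bibitem{BK} K. Burns and A. Katok, Manifolds with non-positive curvature, \emph{Ergodic Theory Dynam. Systems} 5 (1985).

\bibitem{butt.1} K. Butt, Quantitative marked length spectrum rigidity, \emph{Geom. Topol.} 29 (2025).

\bibitem{butt.2} K. Butt, Approximate control of the marked length spectrum by short geodesics, arXiv:2210.15101.

\bibitem{butt.3} K. Butt, Quantitative marked length spectrum rigidity for surfaces, arXiv:2509.16829.

\bibitem{CR} S. Cantrell and E. Reyes, Approximate marked length spectrum rigidity in coarse geometry, \emph{J. Lond. Math. Soc.} 113 (2026), e70437. Numbering as in arXiv:2410.01965.

\bibitem{croke} C. Croke, Rigidity for surfaces of non-positive curvature, \emph{Comment. Math. Helv.} 65 (1990).

\bibitem{croke.survey} C. Croke, Rigidity theorems in Riemannian geometry, in \emph{Geometric methods in inverse problems and PDE control}, Springer, 2004.

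\bibitem{CD} C. Croke and N. Dairbekov, Lengths and volumes in Riemannian manifolds, \emph{Duke Math. J.} 125 (2004).

\bibitem{dress} A. Dress, Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups, \emph{Adv. Math.} 53 (1984).

\bibitem{GMR} A. Gogolev and J. Marshall Reber, A counterexample to marked length spectrum semi-rigidity, arXiv:2309.10882.

\bibitem{GRH} A. Gogolev and F. Rodriguez Hertz, Smooth rigidity for higher dimensional contact Anosov flows, arXiv:2206.06449.

\bibitem{gromov} M. Gromov, Filling Riemannian manifolds, \emph{J. Differential Geom.} 18 (1983).

\bibitem{GT} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, \emph{Invent. Math.} 89 (1987).

\bibitem{GKL} C. Guillarmou, G. Knieper and T. Lefeuvre, Geodesic stretch, pressure metric and marked length spectrum rigidity, \emph{Ergodic Theory Dynam. Systems} 42 (2022).

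\bibitem{GL} C. Guillarmou and T. Lefeuvre, The marked length spectrum of Anosov manifolds, \emph{Ann. of Math.} 190 (2019).

\bibitem{ham} U. Hamenst\"adt, Cocycles, symplectic structures and intersection, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem{HIH} E. Heintze and H.-C. Im Hof, Geometry of horospheres, \emph{J. Differential Geom.} 12 (1977).

\bibitem{HJ} R. Horn and C. Johnson, \emph{Matrix analysis}, 2nd ed., Cambridge University Press, 2013.

\bibitem{karcher} H. Karcher, Riemannian center of mass and mollifier smoothing, \emph{Comm. Pure Appl. Math.} 30 (1977).

\bibitem{katsuda} A. Katsuda, Gromov's convergence theorem and its application, \emph{Nagoya Math. J.} 100 (1985).

\bibitem{LS} H. B. Lawson and J. Simons, On stable currents and their application to global problems in real and complex geometry, \emph{Ann. of Math.} 98 (1973).

\bibitem{NS} B. Nica and J. \v{S}pakula, Strong hyperbolicity, \emph{Groups Geom. Dyn.} 10 (2016).

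\bibitem{otal} J.-P. Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative, \emph{Ann. of Math.} 131 (1990).

\bibitem{otal.2} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, \emph{Rev. Mat. Iberoamericana} 8 (1992).

\bibitem{ruan} Y. Ruan, Filling volume minimality and boundary rigidity of metrics close to a negatively curved symmetric metric, \emph{Trans. Amer. Math. Soc.} (2024).

\bibitem{schneider} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
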